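\documentclass[10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\RR}{\mathrm{RR}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Retire}{\textup{\textsc{Retire}}}
\newcommand{\Tie}{\textup{\textsc{Tie}}}

\title{Information Gathering Without Feedback in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study information gathering in directed radio networks of unknown topology. Every vertex holds a rumor, and all rumors must arrive at a target. The network need not be strongly connected, so a vertex may never learn whether anybody has heard it. The fastest known deterministic protocol needs $\tO(n^{3/2})$ steps, even on acyclic networks.

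We show that $\Oh(n\log^7 n)$ steps suffice on every digraph. Up to logarithmic factors, this determines the deterministic complexity of the problem: it is $n^2/b$ if a message holds $b\le n$ rumors, and $\min\{N,n^2\}$ if messages are unbounded and labels range up to $N$. The main tool is an ever-rolling schedule, which resembles a device in the analysis of quasirandom rumor spreading. Vertices run through cyclic lists whether or not they have news, and a rumor is traced backward from its destination.
\end{abstract}

\section{Introduction}

In a \emph{radio network}, a transmission goes to all out-neighbors of the sender, but a vertex receives it only if none of its other in-neighbors transmits at the same time. When the topology is unknown, random choices are a convenient way to avoid such collisions. A basic question is whether deterministic protocols can be equally fast. For broadcasting a single rumor, near-linear deterministic protocols have long been known~\cite{CGR02,CD18}. We consider the converse task.

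\subsection{Information Gathering}

In the \emph{information gathering} problem, each of $n$ vertices has a rumor, and all rumors must be delivered to a target that is reachable from everywhere. The target receives one message per step, so a star requires $n-1$ steps. Chrobak, Costello, G\k{a}sieniec and Kowalski~\cite{CCGK18} gave an $\Oh(n)$ protocol for trees. For general digraphs, Chrobak, Costello and G\k{a}sieniec~\cite{CCG21} improved the trivial quadratic bound to $\tO(n^{3/2})$, where $\tO$ hides polylogarithmic factors. They achieved $\tO(n)$ on acyclic graphs in a stronger model with acknowledgments, and they noted that randomized protocols achieve $\tO(n)$ on all digraphs. The deterministic complexity was left between $n$ and $n^{3/2}$.

On strongly connected networks, gathering is equivalent to all-to-all exchange (\emph{gossiping}), up to one broadcast. There the best published bound is $\tO(n^{4/3})$~\cite{GRX04,KSYC24}, with improvements for sparse and regular graphs~\cite{WC26}. These protocols repeatedly tell the whole network which rumors have been collected. Such feedback does not exist in a general digraph.

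\subsection{Our Results}

We close the polynomial gap for gathering. Our protocol serves all targets at once.

\begin{thm}\label{thm:main}
There is a deterministic protocol that, on every digraph with distinct labels from $\{1,\dots,n\}$, delivers the rumor of each vertex to all vertices reachable from it in $\Oh(n\log^7 n)$ steps. Apart from rumors, its messages have $\Oh(n\log n)$ bits.
\end{thm}

As in the earlier work, the protocol uses set families that depend only on $n$ and exist by the probabilistic method. Given these, all computations take polynomial time. Together with classical lower bound arguments, the theorem also settles the dependence on the message size and on the label range; see Table~\ref{tab}.

\begin{thm}\label{thm:size}
Let $1\le b\le n$, and let a message hold at most $b$ indivisible rumors and $\Oh(b\log n)$ further bits. Then deterministic gathering is possible in $\Oh((n^2/b)\log^7 n)$ steps and requires $\Omega(n^2/b)$ steps.
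\end{thm}

\begin{thm}\label{thm:labels}
For $n$ vertices with labels from $\{1,\dots,N\}$, deterministic gathering is possible in $\Oh(\min\{N\log^7N,\,n^2\log N\})$ steps and requires $\Omega(\min\{N,n^2\})$ steps.
\end{thm}

An $\tO(n^2/b)$ bound was previously known for strongly connected networks and $b\le\sqrt n$~\cite{CGL02}.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
\bf Setting & \bf Previous bound & \bf This paper & \bf Lower bound\\
\hline\hline
acyclic digraphs & $\tO(n^{3/2})$ \cite{CCG21} & $\tO(n)$ & $\Omega(n)$\\
all digraphs & $\tO(n^{3/2})$ \cite{CCG21} & $\tO(n)$ & $\Omega(n)$\\
$b$ rumors per message & $\Oh(n^2)$ (round robin) & $\tO(n^2/b)$ & $\Omega(n^2/b)$\\
labels up to $N$ & $\tO(\min\{N^{3/2},n^2\})$ \cite{CCG21,KSYC24} & $\tO(\min\{N,n^2\})$ & $\Omega(\min\{N,n^2\})$\\
\hline
\end{tabular}
\caption{Deterministic gathering times. The last row hides powers of $\log N$.}\label{tab}
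\end{table}

\subsection{Related Work on the Techniques}

Our schedule resembles, and is named after, a device in the analysis of quasirandom rumor spreading by Doerr, Friedrich and Sauerwald~\cite{DFS14}. They imagine that every vertex runs through its cyclic list at all times, informed or not. With these \emph{ever-rolling lists}, the contacts do not depend on the progress of the rumor, and one can explore backward in time which vertices reach a given one.

In our setting, the rolling is part of the protocol. Every label owns some time slots, and every vertex cycles through the slots of its ancestors. The competitors at a receiver are then determined by the graph alone. A route that is traced backward through a region of $m$ vertices has a description of $\Oh(m\log n)$ bits, and it can use the slots of $m/2$ labels. This is enough for a union bound over all routes. The second half of the proof shows how vertices learn their ancestors without feedback.

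Several smaller tools are borrowed. Transmitting with geometrically decreasing densities goes back to~\cite{BGI92}. Our tables combine the selectors of~\cite{CGR02} with a property similar to that of the synchronizers in~\cite{CD18}, and the layering of a path in Section~\ref{sec:sweepproofs} is standard in that literature. Leader election by repeated broadcasts appears in~\cite{CGR02}, and replaying a sequence of transmissions in~\cite{GRX04}. Wu and Chrobak~\cite{WC26} assign slots to rumor labels to speed up a single hop. Processing a digraph from its sources is also the approach of~\cite{CCG21}. We interleave time scales as in the restart strategy of~\cite{LSZ93}.

\subsection{Organization}

Section~\ref{sec:model} fixes the model. Section~\ref{sec:general} derives Theorem~\ref{thm:main} from two statements, which are proved in Sections~\ref{sec:schedule} and~\ref{sec:sweep}. Theorems~\ref{thm:size} and~\ref{thm:labels} follow in Section~\ref{sec:lower}. The probabilistic constructions are in the appendix.

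\section{Precise Model and Preliminaries}\label{sec:model}

The network is a loopless digraph $G=(V,E)$ with $V\subseteq[n]=\{1,\dots,n\}$ and $n\ge2$. All vertices start at the same time and know only $n$ and their own labels. In each step, a vertex either transmits or listens. An edge $(u,v)$ \emph{succeeds} if $v$ listens and $u$ is its only transmitting in-neighbor. Then $v$ receives the message of $u$, which always includes the label $u$. Collisions cannot be distinguished from silence. Every procedure below has a fixed duration known to all vertices.

A \emph{schedule} specifies the transmitting vertices for a sequence of steps. It is \emph{known} if each vertex knows when to transmit. A vertex $u$ \emph{reaches} $v$ if there is a walk from $u$ to $v$, possibly of length zero, whose edges succeed at increasing times. In the \emph{round robin} schedule $\RR$ of length $n$, vertex $u$ transmits alone in step $u$, so every edge succeeds.

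\subsection*{Clusters and Districts}

A \emph{cluster} is a set $C$ that induces a strongly connected subgraph. Its \emph{name} is its smallest label. A \emph{card} of $C$ consists of a spanning in-tree and a spanning out-tree of $G[C]$, both rooted at the name. When we say that a cluster has a card, all its members know the same one.

The card defines a \emph{list} of $2|C|$ entries: first the members by non-increasing depth in the in-tree, then the members by non-decreasing depth in the out-tree. Ties are broken by label. Suppose that the members transmit one at a time in this order. Then for all $x,y\in C$, the edges of the walk from $x$ to the root and on to $y$ are attempted in the correct order.

Let $\ell=\lceil\log_2(n+1)\rceil$. A \emph{type} is a pair $(i,\beta)\in[\ell]\times\{0,1\}$. A label has this type if its $i$-th bit is $\beta$, and a cluster has the types of its name. Of two disjoint clusters, each has a type that the other lacks.

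\begin{definition}
Let a subset of $V$ be partitioned into \emph{districts}, and let each vertex know an $\Oh(\log n)$-bit identifier of its district, or that it has none. We write $u\preceq v$, and call $u$ an \emph{ancestor} of $v$, if some path from $u$ to $v$ lies in one district. This includes $u=v$. The \emph{components} are the strongly connected components of the subgraphs induced by the districts.

The partition is \emph{mapped} if every vertex in a district knows its ancestors and every component has a card. A schedule \emph{serves} the partition if, whenever $u\preceq v$, the vertex $u$ reaches $v$ along a walk in their district.
\end{definition}

\subsection*{Blocks and Tables}

A \emph{block} is a sequence $(S_1,\dots,S_{\ell+1})$ of subsets of $[n]$. It \emph{isolates $a$ in $A$} if $S_j\cap A=\{a\}$ for some $j$. To \emph{run} a block takes $\ell+1$ steps, and a participant transmits in step $j$ if it belongs to $S_j$.

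\begin{lem}\label{lem:tables}
For each $g\in[n]$ there is a \emph{table} $T_g$ of $L=\Oh(g\log n)$ blocks with the following properties.
\begin{description}
\item[(T1)] If $A\subseteq[n]$ and $|A|\le g$, then at least half of the elements of $A$ are isolated in $A$ by some block.
\item[(T2)] Let $A_1,\dots,A_L\subseteq[n]$ be non-empty sets with at most $g$ elements in their union, each of which occurs in consecutive sets only. Then for at least $g$ indices $t$, the $t$-th block isolates an element in $A_t$.
\end{description}
\end{lem}

For $g>n$ we put $T_g=T_n$. Running $T_g$ takes $\Oh(g\log^2n)$ steps.

\section{Gathering on General Digraphs}\label{sec:general}

In this section we prove Theorem~\ref{thm:main}, assuming the two theorems stated next. All procedures use messages of $\Oh(n\log n)$ bits.

\begin{thm}\label{thm:schedule}
For a mapped partition, the vertices can learn in $\Oh(n)$ steps a schedule of length $\Oh(n\log^5n)$ that serves it.
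\end{thm}

The length of this schedule does not depend on the effort spent on the map. We can therefore enlarge the districts many times without the costs multiplying.

Cycles make it hard to enlarge districts, so we set some clusters aside and release them gradually. A \emph{state} is a mapped partition of $V$ whose districts are some clusters, called \emph{hubs}, and a possibly empty \emph{remainder} $R$. Its components are called \emph{pieces}, and those in $R$ are \emph{plain}. The edges between distinct plain pieces form an acyclic graph on these pieces.

\begin{thm}\label{thm:sweep}
Given a state, $\Oh(n\log^6n)$ steps suffice to have each piece either \emph{absorbed} into a \emph{knot} or \emph{retired} with a positive integer \emph{stamp} of size $n^{\Oh(1)}$. The members of each piece know the outcome, and the following holds.
\begin{description}
\item[(S1)] The knots are disjoint clusters with cards. Each is a union of pieces that includes at least two hubs.
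\item[(S2)] If an edge leads from a retired piece $C'$ to another retired piece $C$ that is plain, then $C'$ has a smaller stamp than $C$.
\item[(S3)] If a path leads from a retired hub $H'$ to another retired hub $H$, and all its inner vertices lie in retired plain pieces, then $H'$ has a smaller stamp than $H$.
\end{description}
\end{thm}

We need two simple lemmas. The first is a converse of Theorem~\ref{thm:schedule}.

\begin{lem}\label{lem:map}
If a known schedule serves a partition, then five executions of it suffice to map the partition.
\end{lem}
\begin{proof}
Messages from other districts are ignored. In the first execution, vertices forward all labels they know, starting with their own. Each $v$ thus learns its ancestors and their number $a(v)$. In the second they forward the pairs $(u,a(u))$. An ancestor $u$ of $v$ lies in the component of $v$ exactly if $a(u)=a(v)$, so the components are now known. A walk between members of a component stays inside it, and from here on messages from other components are ignored.

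In the third execution, each $v$ maintains and sends an in-tree rooted at itself, initially without edges. On hearing $u$, it unites its tree, the tree of $u$ and the edge $(u,v)$, and it keeps a spanning in-tree of the union. The smallest member of each component obtains a spanning in-tree in this way. It also spreads a token, and every other member records the edge on which the token first arrives. These edges form an out-tree. The fourth execution collects them, and the fifth distributes the card.
\end{proof}

\begin{lem}\label{lem:merge}
Let the districts of a mapped partition be numbered by non-negative integers of size $n^{\Oh(1)}$, with no edge from a higher to a lower district. Then their union can be mapped as one district in $\Oh(n\log^6n)$ steps.
\end{lem}
\begin{proof}
Let $\Sigma$ be the schedule of Theorem~\ref{thm:schedule}. For each $j$, unite districts $2j$ and $2j+1$ into a new district $j$. A path in a new district changes its old district at most once. So the concatenation $\Sigma,\RR,\Sigma$ serves the new partition, and Lemma~\ref{lem:map} maps it. Repeat this $\Oh(\log n)$ times.
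\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Initially every vertex is a hub. A \emph{phase} applies Theorem~\ref{thm:sweep}, makes the knots the new hubs, and makes the set $R'$ of retired vertices the new remainder. To obtain a state again, we must map $R'$.

Let $R_0$ be the union of the retired plain pieces. By (S2), no edge joins two of them with the same stamp. Hence the partition of $R_0$ by stamps is already mapped, and by (S2) again, Lemma~\ref{lem:merge} maps $R_0$. Theorem~\ref{thm:schedule} now gives a schedule $\Sigma$ for the partition of $R'$ into $R_0$ and the retired hubs.

Give a retired hub with stamp $t$ and name $a$ the \emph{key} $tn+a$. The key of $v\in R_0$ is the largest key of a retired hub from which a path through $R_0$ leads to $v$, or $0$ if there is no such hub. The vertices compute their keys by forwarding maxima in $\RR,\Sigma$.

Keys do not decrease along the edges of $G[R']$. This is clear for edges ending in $R_0$, and it follows from (S3) for edges entering a hub. In particular, a walk in $R'$ between vertices of equal key stays within that key class. Each class contains at most one hub. A path in a class either lies in $R_0$ or can be split at its first and last vertex in the hub. Therefore $\Sigma,\RR,\Sigma,\RR,\Sigma$ serves the partition by keys. Lemmas~\ref{lem:map} and~\ref{lem:merge} then map $R'$.

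A phase takes $\Oh(n\log^6n)$ steps, and by (S1) it at least halves the number of hubs. After $\lfloor\log_2n\rfloor+1$ phases no hub is left, so $V$ is mapped as one district. We execute the schedule of Theorem~\ref{thm:schedule} once more, with every vertex forwarding all rumors it has.
\end{proof}

\section{The Ever-Rolling Schedule}\label{sec:schedule}

In this section we prove Theorem~\ref{thm:schedule}. Vertices without a district stay silent. For a component $C$, we write $z\preceq C$ if $z$ is an ancestor of its members.

\subsection{Definition of the Schedule}

For a component $C$ and a label $z$, define the set of entry points
\[
X(C,z)=\{w\in C\colon (u,w)\in E\text{ for some }u\notin C\text{ with }z\preceq u\preceq w\}.
\]
Two labels are \emph{equivalent} for $C$ if they have the same entry points.

An \emph{internal round} consists of two sequences of $n$ steps, each numbered by $[n]$. A component $C$ owns the $2|C|$ steps numbered by its members and uses them to run through its list. No collisions occur, so all members of $C$ reach each other.

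The members of $C$ learn the equivalence classes as follows. In one round robin, all vertices send their district, the name of their component, and their ancestors. Each $w\in C$ can then split $[n]$ according to whether $w\in X(C,z)$. In one internal round the members forward these partitions, always taking common refinements.

The schedule consists of $\Oh(\log^2n)$ identical \emph{passes}. A pass consists of a round robin, an internal round, and $\rho=\Oh(\log n)$ cycles of $n$ \emph{slots} each. The $z$-th slot of a cycle is \emph{owned} by the label $z$. Each of the $\rho n$ slots has its own block, given by Lemma~\ref{lem:scripts} below. A slot owned by $z$ has two parts.
\begin{enumerate}
\item \emph{Inner step.} Each component $C$ regards its list as cyclic and keeps one pointer into it per equivalence class. If $z\preceq C$, the member under the pointer of the class of $z$ transmits, and this pointer advances.
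\item \emph{Outer steps.} For each type $\tau$, the block of the slot is run by the members of all components $C$ of type $\tau$ with $z\preceq C$.
\end{enumerate}
Every vertex can compute its transmission times. A slot has $\Oh(\log^2n)$ steps, so the total length is $\Oh(n\log^5n)$.

\subsection{Backward Analysis}

The following definition records the data of a route that is traced backward.

\begin{definition}
A \emph{script} of size $m\in[n]$ is a sequence $(Z_i,q_i,A_i,B_i)$, $1\le i\le s$, such that
\begin{itemize}
\item $[n]\supseteq Z_1\supseteq\dots\supseteq Z_s$, with $|Z_1|\le m$ and $|Z_s|\ge m/2$,
\item the $q_i$ are positive integers with $\sum_i q_i\le m$, and
\item $\emptyset\ne B_i\subseteq A_i\subseteq[n]$, with $|B_i|\ge|A_i|/2$ and $\sum_i|A_i|\le3m$.
\end{itemize}
To \emph{play} the script, scan the slots of a pass from the last to the first. Move $i$ first skips $4q_i$ slots with owners in $Z_i$. It then tests the following slots with owners in $Z_i$ until it finds one whose block isolates an element of $B_i$ in $A_i$. Move $i+1$ starts with the next slot of the scan.
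\end{definition}

\begin{lem}\label{lem:scripts}
For some $\rho=\Oh(\log n)$, the blocks can be chosen so that every script is played to its end within one pass.
\end{lem}

The skipped slots are used to cross a component.

\begin{lem}\label{lem:inner}
Let $C$ be a component, $\emptyset\ne X\subseteq C$ and $x\in C$. There is a vertex $w\in X$ that reaches $x$ inside $C$ during every stretch of consecutive slots in which at least $4|C|$ slots have an owner $z$ with $X(C,z)=X$.
\end{lem}

Now fix a vertex $r$. For $r\preceq v$, let $I(v)=\{u\colon r\preceq u\preceq v\}$. All walks below lie in the district of $r$.

\begin{lem}\label{lem:pass}
Let $r\preceq v$. Either $r$ reaches $v$ in one pass, or there is a set $F\subseteq I(v)$ with $|F|>|I(v)|/2$ such that, for each $z\in F$, some $u\in I(v)$ with $z\not\preceq u$ reaches $v$ in one pass.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:schedule}]
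Let $r\preceq v$. We choose vertices $v=v_0,v_1,\dots$ such that $v_{j+1}\in I(v_j)$ reaches $v_j$ in one pass, and we stop when $r$ reaches $v_j$ in one pass. Consider any $v_a$ and put $m=|I(v_a)|$. We show that after $\Oh(\log n)$ further choices, we have stopped or $|I(v_j)|\le3m/4$. It follows that $\Oh(\log^2n)$ passes suffice.

Call $x\in I(v_a)$ \emph{heavy} if $|I(x)|>3m/4$. Suppose that $v_j$ is heavy and we do not stop. Lemma~\ref{lem:pass} gives a set $F\subseteq I(v_j)$ with $|F|>3m/8$. Fewer than $m/4$ vertices of $I(v_a)$ fail to be ancestors of a given heavy vertex, so more than a third of $F$ are its ancestors. By averaging, some $z\in F$ is an ancestor of more than a third of the heavy vertices in $I(v_j)$.

Let $v_{j+1}$ be the vertex that the lemma provides for this $z$. Since $z\not\preceq v_{j+1}$, none of those heavy vertices lies in $I(v_{j+1})\subseteq I(v_j)$. The number of heavy vertices in $I(v_j)$ thus shrinks by a factor of $2/3$ with each choice. After $\Oh(\log n)$ choices, $v_j$ cannot be heavy.
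\end{proof}

\subsection{Proofs of the Lemmas Used in the Backward Analysis}

Lemma~\ref{lem:scripts} is proved in the appendix.

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
Take the walk from $\min X$ along the in-tree to the root and along the out-tree to $x$. Let $w$ be the last vertex of this walk that lies in $X$.

The labels $z$ with $X(C,z)=X$ satisfy $z\preceq C$ and share one pointer. During the stretch it advances at least $4|C|$ times, so it passes once through the whole list in order. In the inner step of such a slot, exactly one member of $C$ transmits, and no vertex of $C\setminus X$ has a transmitting in-neighbor outside $C$. All edges of the walk after $w$ end in $C\setminus X$. Hence they succeed in the correct order.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pass}]
Put $I=I(v)$ and $m=|I|$. The set $I$ is a union of components. Order it linearly so that each component is an interval and edges between components point forward. For a component $C\subseteq I$ with $r\notin C$, let $\In(C)$ be the set of vertices of $I\setminus C$ with an edge into $C$. It is non-empty. Call $z\in I$ \emph{safe at $C$} if $z$ is an ancestor of all of $\In(C)$.

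If $z\in I$, then every in-neighbor $u\notin C$ of $C$ with $z\preceq u$ belongs to $I$. Consequently,
\begin{equation}\label{eq:safe}
\{u\notin C\colon u\text{ has an edge into }C,\ z\preceq u\}=\In(C)\qquad\text{if $z$ is safe at $C$.}
\end{equation}
In particular, all labels that are safe at $C$ have the same non-empty set $X_C$ of entry points.

We now build a script while playing it. Let $x_1=v$. Given $x_i\in I$, let $C_i$ be its component. If $r\in C_i$, stop. Otherwise let $Z_i$ be the set of labels in $I$ that are safe at all of $C_1,\dots,C_i$. If $|Z_i|<m/2$, stop as well.

If we have not stopped, let $w_i$ be the vertex of Lemma~\ref{lem:inner} for $C_i$, $X_{C_i}$ and $x_i$. It has an in-neighbor in $\In(C_i)$. Choose a type $\tau_i$ that the component of this in-neighbor has and $C_i$ lacks. Let $A_i$ be the set of in-neighbors of $w_i$ in $\In(C_i)$ whose components have type $\tau_i$. Let $B_i$ consist of the first $\lceil|A_i|/2\rceil$ elements of $A_i$, and put $q_i=|C_i|$. Play move $i$, and let $x_{i+1}\in B_i$ be an element that it isolates.

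We check that the data form a script whenever a move is about to be played. Each $C_{i+1}$ precedes $C_i$, so $\sum_iq_i\le m$. For a completed move $i$, at least half of $A_i$ lies at or after $x_{i+1}$ and before $C_i$. These ranges are disjoint for different moves. So the completed moves contribute at most $2m$ to $\sum_i|A_i|$, and the current move at most $m$. By Lemma~\ref{lem:scripts}, we never run out of slots. Thus the construction stops at some $x_s$.

Consider the slot found by move $i$. By~\eqref{eq:safe}, the in-neighbors of $w_i$ that take part in its run for type $\tau_i$ are exactly those in $A_i$, and $w_i$ listens. So the edge $(x_{i+1},w_i)$ succeeds. The slots skipped by move $i$ come later in time, and during their stretch $w_i$ reaches $x_i$ by Lemma~\ref{lem:inner}. By induction, each of $x_1,\dots,x_s$ reaches $v$ during the slots of the pass.

The internal round and the round robin come before the slots. Hence every vertex of $C_i$ and every vertex of $\In(C_i)$ reaches $v$ in one pass. If $r\in C_s$, we are done. Otherwise take $F=I\setminus Z_s$. For each $z\in F$, some $\In(C_i)$ contains a vertex $u$ with $z\not\preceq u$.
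\end{proof}

\section{The Forward Sweep}\label{sec:sweep}

In this section we prove Theorem~\ref{thm:sweep}. A piece is \emph{alive} until it is retired or absorbed, and it is silent afterwards. We use two procedures, each with a parameter $g$ that is a power of two. Their outcome is valid whatever collisions occur, and they make progress near the sources of the alive graph.

\subsection{The Two Procedures}

Each alive piece holds a non-empty set of types, its \emph{flags}. Initially a hub holds its own types and a plain piece holds all types. Flags are only ever dropped, and an absorbed piece drops all of them. A vertex holds the flags of its piece. Informally, a plain piece keeps the flag $\varphi$ as long as an alive hub of type $\varphi$ might lead to it.

Let $d_\varphi(v)$ be the number of in-neighbors of $v$ outside its piece that hold $\varphi$. The vertex $v$ stores an upper bound $e_\varphi(v)$ on this number. An initial round robin makes all these bounds exact.

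\paragraph{Procedure $\Retire(g)$.}
\begin{enumerate}
\item For each flag $\varphi$ and type $\tau$, the members of the pieces of type $\tau$ that hold $\varphi$ run $T_g$. If $e_\varphi(v)\le g$, then $v$ \emph{refreshes} this bound. The new value is twice the number of distinct vertices outside its piece that it heard in the runs for $\varphi$.
\item For each flag $\varphi$, the plain pieces of size at most $g$ that hold $\varphi$ run through their lists, in $2g$ steps. A member \emph{signs} if $e_\varphi(v)=0$, and signatures are forwarded. A vertex that obtains the signatures of its whole piece drops $\varphi$.
\item The alive hubs of size at most $g$ run through their lists. A member signs if $e_\varphi(v)=0$ for every flag $\varphi$ that the hub lacks. A vertex that obtains the signatures of its whole hub drops all flags.
\end{enumerate}
Drops take effect at the end of the call. A piece that loses its last flag here is retired, and its stamp is the serial number of the call.

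\paragraph{Procedure $\Tie(g)$.}
During a call, every alive vertex $v$ maintains a union $K(v)$ of pieces, initially its own piece. It stores their cards, which of them are hubs, and a spanning in-tree of $K(v)$ rooted at $v$. This information is attached to every message. A receiver adds it to its own and merges the trees as in Lemma~\ref{lem:map}.

The call has stages $h=1,2,4,\dots,g$. A \emph{flood} in stage $h$ consists of two runs of $T_{8h}$. Its sources are \emph{active}, that is, they take part, from the start. Any other alive vertex becomes active with the block after its first reception in this flood. Tracing first receptions backward gives each such vertex a \emph{flood path} from a source. Sources count as reached and have trivial paths. Stage $h$ proceeds as follows.
\begin{enumerate}
\item All alive vertices run $T_{8h}$. Those with $|K(v)|\ge h$ become the \emph{candidates} of the stage.
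\item For each type $\tau$, flood from the members of the alive hubs of type $\tau$.
\item For each type $\tau$ in turn, flood from the candidates whose labels have type $\tau$. Any other candidate that is reached withdraws.
\item Flood from the remaining candidates, the \emph{leaders}. The \emph{cell} of a leader is the set of vertices whose flood paths start at it. From now on, a leader can send a message to its entire cell by a \emph{replay}, in which all vertices repeat their transmission times of this flood.
\item Each leader $s$ \emph{polls} the set $Y=K(s)$, giving up if $|Y|\ge2h$. It sends $Y$ and its in-tree by a replay. In the next $2h$ steps, the members of $Y$ are assigned one step each, by non-increasing depth. Those in the cell of $s$ answer in their step with their flood path, and they forward the answers to this poll that they have received. The leader gives up unless it obtains answers from all of $Y$.
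\item Let $W$ be the union of the pieces that meet the reported paths. The leader polls $W$ in the same way.
\end{enumerate}
At the end of stage $g$, each leader that has not given up and whose set $W$ contains at least two hubs announces a card of $W$ by a replay. This makes $W$ a knot.

Every message describes a constant number of forests and sets, so it has $\Oh(n\log n)$ bits. $\Retire(g)$ takes $\Oh(g\log^4n)$ steps and $\Tie(g)$ takes $\Oh(g\log^3n)$ steps.

\subsection{Forward Analysis}

The sweep proceeds in \emph{ticks} $t=1,2,\dots$. In tick $t$ it calls $\Retire(g)$ and then $\Tie(g)$ for each power of two $g\le4n$ that divides $t$, in increasing order. For the analysis we let it run forever. The first two lemmas say that the procedures do no harm.

\begin{lem}\label{lem:retire}
The following holds throughout the sweep.
\begin{enumerate}
\item[(a)] $d_\varphi(v)\le e_\varphi(v)$ for alive $v$, and $e_\varphi(v)\le2d_\varphi(v)$ at the moment of a refresh.
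\item[(b)] In steps 2 and 3 of $\Retire$, if all members of a participating piece sign, then all obtain every signature. Otherwise none does.
\item[(c)] Let a path lead from a hub $H'$ to another piece $C$, with all inner vertices in plain pieces. If at the start of a call $H'$ is alive and none of the pieces on the path has been absorbed, then $C$ is not retired by the end of this call.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:sound}
The knots produced by $\Tie(g)$ consist of pieces that were alive, satisfy (S1), and have at least $g$ vertices each.
\end{lem}

A \emph{source component} is a strongly connected component of the graph on the alive vertices that no edge from another alive vertex enters. The execution of $\Tie$ inside a source component does not depend on the rest of the graph or on the flags.

\begin{lem}\label{lem:tie}
If a source component $Q$ contains at least two hubs, then $\Tie(g)$ produces a knot in $Q$ for some power of two $g\le n$.
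\end{lem}

We count one \emph{drop} whenever a vertex loses a flag. There are at most $2\ell n$ drops in total.

\begin{lem}\label{lem:progress}
If some piece is alive after tick $t$, then for some $g\ge1$ there are at least $g/4$ drops in the ticks $t-g+1,\dots,t+g$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:sweep}]
Suppose that a piece is alive after tick $t^*$. By Lemma~\ref{lem:progress}, the ticks $1,\dots,t^*$ are covered by intervals $J$ that contain at least $|J|/8$ drops each. In a minimal subcover, no tick belongs to three intervals. Hence $t^*\le\sum|J|\le8\cdot2\cdot2\ell n$, and the sweep may stop after $32\ell n+1$ ticks.

Each of the $\Oh(\log n)$ values of $g$ is used in $\Oh(\ell n/g)$ ticks and costs $\Oh(g\log^4n)$ steps each time. This gives $\Oh(n\log^6n)$ steps.

Property (S1) is Lemma~\ref{lem:sound}, and (S3) follows from Lemma~\ref{lem:retire}(c). By Lemma~\ref{lem:retire}(a), a plain piece drops a flag in $\Retire$ only if no outside in-neighbor holds it at the start of the call. When it is retired, these in-neighbors have therefore lost all flags in earlier calls. This is (S2).
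\end{proof}

\subsection{Proofs of the Lemmas Used in the Forward Analysis}\label{sec:sweepproofs}

\begin{proof}[Proof of Lemma~\ref{lem:retire}]
We use induction over the calls.

(a) The number $d_\varphi(v)$ never grows, so only refreshes need to be checked. Let $A$ be the set counted by $d_\varphi(v)$. Then $|A|\le e_\varphi(v)\le g$, and by (T1) the table isolates at least half of $A$. For an isolated $u$, take a type that the piece of $u$ has and the piece of $v$ lacks. In the run for $\varphi$ and this type, the piece of $v$ is silent, so $v$ hears $u$. Thus $v$ counts between $|A|/2$ and $|A|$ vertices.

(b) Suppose that all members sign. In step 2, no outside in-neighbor holds $\varphi$, so none transmits. In step 3, no other alive hub has an edge into the piece, because every such hub holds a flag that the piece lacks. In both cases the list is run without collisions. The second assertion is clear.

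(c) Let $\varphi$ be a flag of $H'$; if $C$ is a hub, choose one that $C$ lacks. The hub $H'$ holds $\varphi$ while it is alive. By (a), each plain piece on the path can drop $\varphi$ only in a later call than the piece before it. So all of them still hold $\varphi$ at the end of the call. This settles the case that $C$ is plain. If $C$ is a hub, then one of its members has always had $d_\varphi>0$ and has never signed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Consider a leader $s$ whose first poll succeeds. Every vertex on a reported path is reachable from $s$ along that path. It also has a path to $s$, through the end of the reported path and the in-tree of $Y$. Since pieces are strongly connected, $W\supseteq Y$ is a cluster. The cards of its pieces have traveled with the flood and the answers. So $W\subseteq K(s)$, and $s$ knows enough edges to form an in-tree for the second poll and a card.

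If the second poll succeeds, then $W$ lies in the cell of $s$. A replay has exactly the same successful edges as the original flood, so all of $W$ receives the announcement. Cells are disjoint, and hence so are the knots. Finally, in stage $g$ we have $|W|\ge|Y|\ge g$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tie}]
Imagine that the stages continue through all powers of two, without announcements. Every vertex of $Q$ is a candidate in stage $1$. Let $h\le n$ be the last stage with a candidate in $Q$. Since stage $2h$ has none,
\begin{equation}\label{eq:small}
|K(v)|<2h\qquad\text{for all $v\in Q$ throughout stage $h$.}
\end{equation}

For $P\subseteq Q$, let $\Gamma[P]\subseteq Q$ consist of $P$ and its alive in-neighbors. If $|\Gamma[P]|\le8h'$, then (T1) implies that after step 1 of stage $h'$,
\begin{equation}\label{eq:half}
\Bigl|\bigcup\nolimits_{v\in P}K(v)\Bigr|\ge|\Gamma[P]|/2.
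\end{equation}
Indeed, a vertex isolated in $\Gamma[P]$ either lies in $P$ or is heard by a vertex of $P$. It follows that $|\Gamma[\{v\}]|<4h$ for every $v\in Q$. Otherwise $2h'\le|\Gamma[\{v\}]|<4h'$ for a power of two $h'\ge2h$, and $v$ would be a candidate in stage $h'$.

We show that every flood of stage $h$ with a source in $Q$ reaches all of $Q$.

\emph{A path with few in-neighbors is crossed in the first run.} Let $P=(v_0,\dots,v_p)$ be a path in $Q$ from a source, with $|\Gamma[P]|\le8h$. Suppose that $v_p$ is not reached in the first run. The \emph{layer} of a vertex is the largest $i\ge1$ for which it has an edge to $v_i$, if there is one. For the $t$-th block, let $i$ be the highest layer with an active vertex, and let $A_t$ be the set of active vertices in this layer. Such a layer exists because $v_0$ is active.

The set $A_t$ consists of all active in-neighbors of $v_i$. The vertex $v_i$ is not active: for $i=p$ this is our assumption, and for $i<p$ its layer exceeds $i$. So if the block isolates an element in $A_t$, then $v_i$ is reached, $i<p$, and the highest layer rises. This can happen fewer than $p$ times. On the other hand, every vertex occurs in consecutive sets $A_t$ only. By (T2) it happens at least $\min\{8h,n\}\ge p$ times, a contradiction.

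\emph{No vertex is first reached in the second run.} Suppose that $v\in Q$ is, and let $P$ be its flood path. We have just shown that $|\Gamma[P]|>8h$. Adding the vertices of $P$ one at a time, we find $P'\subseteq P$ with $4h\le|\Gamma[P']|<8h$. The flood brings to $v$ everything that the vertices of $P'$ knew after step 1. So $|K(v)|\ge2h$ by~\eqref{eq:half}, contradicting~\eqref{eq:small}.

\emph{No vertex is missed.} The set of active vertices of $Q$ is thus constant during the second run. If it is not $Q$, then some inactive vertex of $Q$ has an active in-neighbor. It has fewer than $4h$ of them, so by (T1) it is reached in the second run. This is impossible.

Now consider $\Tie(h)$. The names of two hubs of $Q$ differ in some bit. By step 2 of stage $h$, every vertex of $Q$ learns of a hub with either value of this bit. In step 3, each flood leaves at least one candidate in $Q$ and makes the remaining ones agree on its type. So $Q$ has exactly one leader $s$, and its cell contains $Q$.

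Both polled sets lie in $K(s)\subseteq Q$ and have fewer than $2h$ vertices by~\eqref{eq:small}. Their members answer one at a time, and no alive vertex outside $Q$ can interfere. Both polls succeed, and $W$ contains two hubs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:progress}]
Consider the situation after tick $t$. A plain piece is \emph{due} if it holds a flag $\varphi$ with $d_\varphi(v)=0$ for all members $v$. A hub is due if it is alive and $d_\varphi(v)=0$ for all members $v$ and all flags $\varphi$ that it lacks.

\emph{Case 1: some piece $C$ is due.} If $C$ is plain, fix one flag that makes it due. Call the bounds $e_\varphi(v)$ in the condition \emph{relevant}. Let $g\le4n$ be the smallest power of two that is at least $|C|$ and at least all relevant bounds. Any later refresh sets a relevant bound to zero. So by Lemma~\ref{lem:retire}(b), every member of $C$ loses a flag at the latest in the next call of $\Retire(g)$, which comes within $g$ ticks. If $|C|>g/2$, we are done.

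Otherwise some relevant bound satisfies $g/2<e_\varphi(v)\le g$. Let $t'$ be the largest multiple of $g$ with $t'\le t$, and regard the initialization as a refresh in tick $0$. The last refresh of this bound happened in tick $t'$ or later, since otherwise $\Retire(g)$ would have refreshed it in tick $t'$. At that moment $d_\varphi(v)>g/4$, and now $d_\varphi(v)=0$. Hence there were more than $g/4$ drops in the ticks $t',\dots,t$.

\emph{Case 2: no piece is due.} A plain piece that holds $\varphi$ then has an outside in-neighbor that holds $\varphi$. The plain pieces form an acyclic graph, so going backward we arrive at an alive hub that holds $\varphi$. Let $Q$ be a source component. By this observation it contains a hub $H$. As $H$ is not due, some outside in-neighbor holds a flag that $H$ lacks. So $Q$ contains a second hub.

Every piece of $Q$ is the end of a path in $Q$ as in Lemma~\ref{lem:retire}(c): take a shortest path to it from the hubs of $Q$ other than itself. Hence all of $Q$ stays alive until a knot meets it. Such a knot is strongly connected and therefore lies in $Q$.

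By Lemma~\ref{lem:tie}, there is a smallest $g\le n$ for which $\Tie(g)$ produces a knot in $Q$. This call comes within $g$ ticks. So within $g$ ticks a first knot appears in $Q$, and it is produced by some $\Tie(g')$ with $g'\ge g$. By Lemma~\ref{lem:sound}, it causes at least $g$ drops.
\end{proof}

\section{Lower Bounds for Short Messages and Large Labels}\label{sec:lower}

Both lower bound arguments in this section are known, and we include them for completeness. For the first see~\cite{GP02,CGL02}. The second is Bassalygo's bound for cover-free families, see~\cite{DR82}.

\begin{proof}[Proof of Theorem~\ref{thm:size}]
For the upper bound, replace each step of Theorem~\ref{thm:main} by $\Oh(n/b)$ steps with the same transmitters, and send each message in parts.

For the lower bound, take a path $v_1,\dots,v_n$ with target $v_n$, and add all edges $(v_j,v_i)$ with $j>i$. If $v_i$ and $v_j$ with $i<j$ both transmit, then $(v_i,v_{i+1})$ fails. So at most one edge of the path succeeds per step. The edge $(v_i,v_{i+1})$ must carry $i$ rumors, which requires $\sum_{i<n}i/b$ steps in total.
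\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:labels}]
The first upper bound is Theorem~\ref{thm:main} with $N$ in place of $n$. For the second we use the result of~\cite{KSYC24} that some sequence of $\Oh(n^2\log N)$ subsets of $[N]$ isolates the elements of every $n$-element set in every prescribed order. Used as a schedule, it lets the edges of any path succeed in order.

Call a family \emph{$k$-cover-free} if no member is contained in the union of at most $k$ others. We claim that such a family with $M$ members has at least $\min\{M,\binom{k+2}{2}\}$ points. This is clear for $k=0$. Let $k\ge1$. If all members have at most $k$ points, then each has a point that lies in no other member. Otherwise delete a member with at least $k+1$ points, together with its points. The rest is $(k-1)$-cover-free, and induction proves the claim.

Now consider stars with $n-1$ leaves directed towards a target with label $N$. A leaf never hears anything, so for fixed rumors its set of transmission times depends only on its label. Every leaf must transmit alone at some time before the protocol ends. The $N-1$ sets of times are therefore $(n-2)$-cover-free, and the protocol needs at least $\min\{N-1,\binom n2\}$ steps.
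\end{proof}

\section{Conclusion and Outlook}

We have shown that neither randomness nor feedback is needed to gather information in near-linear time. Once vertices know their ancestors, one ever-rolling schedule serves all pairs, and this knowledge can be built up with polylogarithmically many such schedules.

We did not optimize the logarithmic factors, and their correct power remains open. It would also be useful to construct the blocks of Lemma~\ref{lem:scripts} explicitly. Finally, the lower bound of Theorem~\ref{thm:labels} uses a network without feedback. For strongly connected networks with polynomially large labels, $\tO(n^{4/3})$ steps suffice~\cite{GRX04}, and we do not know whether near-linear time is possible.

\appendix
\section{Probabilistic Constructions Used in the Analysis}

In a \emph{random block}, each label belongs to $S_j$ with probability $2^{-j}$, all choices being independent. Let $\emptyset\ne B\subseteq A\subseteq[n]$ with $|B|\ge|A|/2$, and choose $j\le\ell+1$ with $2|A|\le2^j<4|A|$. The block isolates an element of $B$ in $A$ with probability at least
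\begin{equation}\label{eq:iso}
|B|\,2^{-j}\bigl(1-|A|\,2^{-j}\bigr)\ge1/16.
\end{equation}
We also use the Chernoff bound: a binomial variable with mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$.

\begin{proof}[Proof of Lemma~\ref{lem:tables}]
Take $L=\lceil cg\ln n\rceil\ge32g$ independent random blocks. If (T1) fails for $A$, then the elements that are never isolated form a set $B$ with $|B|>|A|/2$. There are at most $(2n+1)^g$ such pairs $(A,B)$, and by~\eqref{eq:iso} each is missed by all blocks with probability at most $(15/16)^L$.

A sequence as in (T2) is given by at most $g$ labels with one interval each. So there are at most $(nL^2+1)^g$ sequences. By~\eqref{eq:iso} and the Chernoff bound, each violates (T2) with probability at most $e^{-L/128}$. For a large constant $c$, the total failure probability is less than one.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scripts}]
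Give the slots independent random blocks, with $\rho=\lceil c\ln n\rceil\ge128$. A script of size $m$ has at most $m$ moves. It is determined by the numbers $q_i$, by the elements $z\in Z_1$ together with the last $i$ for which $z\in Z_i$, and by the at most $3m$ pairs $(a,i)$ with $a\in A_i$, each with a bit for membership in $B_i$. Hence there are $n^{\Oh(m)}$ scripts of size $m$.

Fix one of them and reveal the blocks in the order of the scan. No slot is tested twice, so by~\eqref{eq:iso} each test succeeds with probability at least $1/16$, whatever happened before. If the script is not finished, then every slot with an owner in $Z_s$ has been skipped or tested. In that case there were at least $\rho m/2-4m\ge\rho m/4$ tests and fewer than $m$ successes. By comparison with a binomial variable, this has probability at most $e^{-\rho m/512}$. For a large constant $c$, we have $\sum_{m\ge1}n^{\Oh(m)}e^{-\rho m/512}<1$.
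\end{proof}

\end{document}
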